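\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
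\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tAd}{\mathtt{Ad}}
\newcommand{\tB}{\mathtt{B}}
\newcommand{\tJd}{\mathtt{Jd}}
\newcommand{\tM}{\mathtt{M}}
\newcommand{\tR}{\mathtt{R}}
\newcommand{\tm}{\mathtt{m}}
\newcommand{\tc}{\mathtt{c}}
\newcommand{\MSpec}{\mathtt{M}\text{-}\mathsf{Spec}}
\newcommand{\flow}{\mathsf{U}\Gamma}
\newcommand{\cflow}{\widetilde{\mathsf{U}\Gamma}}
\newcommand{\bdry}{\partial_\infty\Gamma}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\br}{\mathbf{r}}
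\newcommand{\bF}{\mathbf{F}}
\newcommand{\brho}{\boldsymbol{\rho}}

\title[Hitchin representations and proper actions]{Hitchin representations and proper affine actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\sG$ be a split real semisimple adjoint group. We prove that a Hitchin representation of a closed surface group into $\sG$ is the linear part of a proper affine action on the Lie algebra of $\sG$ if and only if it is not Fuchsian. The Fuchsian case answers a question of Ghosh.

Two further results enter the proof. An affine action of a hyperbolic group with suitably Anosov linear part is proper exactly when its normalized Margulis spectrum avoids the origin, in any dimension of the neutral space. Also, every non-Fuchsian Hitchin representation strictly dominates a Fuchsian one for the length function attached to the principal $\fsl_2$.
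\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main results}

Margulis \cite{Mar} discovered that non-abelian free groups can act properly by affine maps on $\R^3\cong\fsl_2(\R)$. Smilga \cite{Smi} found such actions on the Lie algebra of every noncompact semisimple group. For the fundamental group $\Gamma$ of a closed oriented surface $\Sigma$ of genus at least two, the first results were negative. Mess \cite{Mess} and Goldman--Margulis \cite{GM} ruled out proper actions on $\R^3$. Labourie \cite{Lab01} ruled out linear parts which factor through a Fuchsian group and an irreducible representation of $\SL_2(\R)$. Danciger--Zhang \cite{DZ} and Labourie \cite{Lab22} ruled out actions on $\R^n$ whose linear part is Hitchin in $\SL_n(\R)$. In the other direction, Danciger--Gu\'eritaud--Kassel \cite{DGK} obtained proper affine actions of $\Gamma$ from uniformly contracting deformations of representations. Recently, Bridgeman--Canary--Sambarino \cite{BCS} showed that every non-Fuchsian quasifuchsian representation in an explicit neighborhood of the Fuchsian locus is the linear part of a proper action on $\fsl_2(\mathbb C)$.

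Ghosh \cite{Gh} studied the action of $(\rho,u):\Gamma\to\SL_n(\R)\ltimes\fsl_n(\R)$ on $\fsl_n(\R)$, where the cocycle $u$ is a tangent vector to the Hitchin component at $\rho$. His main theorem \cite[Theorem 5.3.10]{Gh} says that the action is not proper if $\rho$ is Fuchsian and $u$ corresponds to a sum of holomorphic differentials in which at most one even degree occurs. He asked which cocycles give non-proper actions, and suggested that all of them might \cite[Question 1]{Gh} (see also \cite{Gh2}). At Zariski dense Borel Anosov representations into $\SL_3(\R)$, Sambarino \cite{Sam} proved non-properness for the cocycles tangent to a level set of the Hilbert entropy.

We show that the suggested answer is correct at every Fuchsian representation and wrong at every other point of the Hitchin component. Let $\fg$ be a split real semisimple Lie algebra and let $\sG$ be the group of real points of its adjoint group, for instance $\sG=\PGL_n(\R)$.

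\begin{theorem}[see Theorems \ref{thm.fuchsian} and \ref{thm.main}]\label{thm.A}
Let $\rho:\Gamma\to\sG$ be a Hitchin representation of a closed surface group.
\begin{enumerate}
\item If $\rho$ is Fuchsian, then there is no cocycle $u:\Gamma\to\fg$ for which $(\rho,u)(\Gamma)$ acts properly on $\fg$.
\item If $\rho$ is not Fuchsian, then the cocycles $u$ for which $(\rho,u)(\Gamma)$ acts properly on $\fg$ form a non-empty open cone.
\end{enumerate}
\end{theorem}

The cone in (2) is determined by the Margulis invariants $\tM(\gamma)$, through the following criterion.

\begin{theorem}[see Theorem \ref{thm.criterion}]\label{thm.B}
Let $(\rho,u)$ be an affine action of a non-elementary hyperbolic group whose linear part has a neutral splitting (Definition \ref{def.split}). The action is proper if and only if the normalized Margulis spectrum $\MSpec(\rho,u)$ does not contain $0$.
\end{theorem}

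The hypothesis holds for all the Anosov linear parts considered in \cite{Gh}, and in particular for the adjoint action of a Borel Anosov representation. For real valued Margulis invariants the criterion goes back to Goldman--Labourie--Margulis \cite{GLM} and Ghosh--Treib \cite{GT}. For vector valued invariants, Ghosh proved the ``if'' part, and proved the ``only if'' part for spectra contained in a line through the origin \cite[Propositions 5.1.3 and 5.1.5]{Gh}. Related criteria have been announced by Kassel--Smilga \cite{KS}. We have not seen that manuscript, but to our knowledge it includes non-properness when $0$ is an interior point of the spectrum (compare \cite{Sam}). Our argument needs no assumption on the position of $0$ in the spectrum. It rests on a division theorem of Stromquist--Woodall \cite{SW}.

The proper actions in Theorem \ref{thm.A} come from a domination theorem. Let $L_\rho(\gamma)$ be the component of the Jordan projection of $\rho(\gamma)$ along the principal $\fsl_2$, normalized to be the hyperbolic length when $\rho$ is Fuchsian. For $\sG=\PGL_n(\R)$, if $\lambda_1>\dots>\lambda_n$ are the logarithms of the moduli of the eigenvalues, then
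\[L_\rho(\gamma)=\frac{6}{n(n^2-1)}\sum_{i<k}(\lambda_i-\lambda_k)(\rho(\gamma)).\]

\begin{theorem}[see Theorem \ref{thm.domination}]\label{thm.C}
Let $\rho:\Gamma\to\sG$ be Hitchin and not Fuchsian. Then there are a hyperbolic structure $j$ on $\Sigma$ and $\varepsilon>0$ such that the hyperbolic lengths satisfy $\ell_j(\gamma)\leq(1-\varepsilon)L_\rho(\gamma)$ for all $\gamma\in\Gamma$.
\end{theorem}

For $\PGL_3(\R)$ the function $L_\rho$ is the Hilbert length, and this is a theorem of Tholozan \cite{Tho}. For $n\geq4$ the analogous statement about Hilbert lengths is false, by an argument of Labourie recorded in \cite{LZ}. Gupta \cite{Gup} recently proved that a Hitchin representation into $\PSL_n(\R)$ dominates a self-dual one, not necessarily strictly, in Hilbert length, and likewise in translation length. His key step is that these lengths, and the fundamental weight lengths, are convex in Bonahon--Dreyer coordinates. For $n=2$ this is due to Bestvina--Bromberg--Fujiwara--Souto \cite{BBFS}.

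We use the same kind of convexity, and prove it for all simply laced groups in Theorem \ref{thm.convex}. In type $A$ that statement is Gupta's. As in \cite{Gup}, the mechanism is Kingman's theorem \cite{Kin} on matrices with log-convex entries. Positivity of holonomy matrices for surfaces with punctures or boundary is due to Fock--Goncharov \cite{FG} and, through canonical bases in general type, to Ishibashi--Oya \cite{IO}.

What distinguishes $L_\rho$ is that its first variation vanishes in all directions normal to the Fuchsian locus. We join $\rho$ to a Fuchsian representation by a path which meets this locus normally and along which lengths are convex. This gives a domination which is sharp on a prescribed curve. Comparing two such dominations on a finite cover gives Theorem \ref{thm.C}. Finally, along a convex path from the strictly dominated representation to $\rho$, all lengths grow at a uniform rate at the endpoint. The velocity there is a proper cocycle.

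\subsection{Plan of the paper}

Section \ref{sec.prelim} collects what we need about total positivity and about Anosov and Hitchin representations. Section \ref{sec.affine} expresses Margulis invariants through cocycles over the flow and over the boundary. Section \ref{sec.length} is independent of Section \ref{sec.affine}. In subsections \ref{sec.paths} and \ref{sec.convex} we construct convex paths of representations, and in subsections \ref{sec.shear} and \ref{sec.dom} we deduce Theorem \ref{thm.C}. In Section \ref{sec.proper} we prove Theorem \ref{thm.B} and then the two halves of Theorem \ref{thm.A}.

\section{Preliminaries}\label{sec.prelim}

\subsection{Split Lie groups and total positivity}

Fix a Cartan subspace $\fa\subset\fg$, simple roots $\alpha_1,\dots,\alpha_r$ and Chevalley generators $e_i,f_i,h_i$. Let $\fa^{++}$ be the open Weyl chamber, $\fa^+$ its closure, $\omega_0$ the longest element of the Weyl group and $\tJd:\sG\to\fa^+$ the Jordan projection. We write $\fg=\fn^+\oplus\fa\oplus\fn^-$ and $\sN^\pm=\exp\fn^\pm$. The simple roots identify the centralizer $\sT$ of $\fa$ with $(\R^*)^r$, and $\sA=\exp\fa$ is its identity component. Let $o^\pm$ be the points of the full flag variety with stabilizers $\sT\sN^\pm$.

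Let $H=\sum r_ih_i$ be defined by $\alpha_i(H)=2$ for all $i$. The $r_i$ are positive, and we put $E=\sum\sqrt{r_i}\,e_i$ and $F=\sum\sqrt{r_i}\,f_i$. The triple $(E,H,F)$ spans the principal subalgebra $\fs$ and defines an embedding $\iota:\PGL_2(\R)\to\sG$. We set
\[\sS=\iota(\PSL_2(\R)),\qquad s=\iota\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad g^\dagger=sg^{-1}s.\]
The involution $s$ represents $\omega_0$ and exchanges $o^+$ and $o^-$. Define $i^*$ by $\alpha_{i^*}=-\omega_0\alpha_i$. Since $\tAd_sE=-F$ and $r_{i^*}=r_i$, the anti-automorphism $\dagger$ exchanges $x_i(a):=\exp(ae_i)$ and $y_{i^*}(a):=\exp(af_{i^*})$.

Let $\tB$ be the invariant symmetric form on $\fg$ with $\tB(h_i,h_i)=2$ whenever $\alpha_i$ is a long root of its simple factor. We have an $\sS$-invariant orthogonal splitting $\fg=\fs\oplus\fs^\perp$. Put
\[\varphi=\tB(H,\cdot)\in\fa^*,\qquad d=\varphi(H)>0.\]
When $\fg$ is simply laced, $\varphi(h_i)=2$ for all $i$, so $\varphi$ is the sum of the positive roots.

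Fix a reduced word $(i_1,\dots,i_N)$ for $\omega_0$ and define
\[\sN^+_{>0}=\{x_{i_1}(a_1)\cdots x_{i_N}(a_N)\mid a_k>0\},\quad \sN^-_{>0}=\{y_{i_1}(b_1)\cdots y_{i_N}(b_N)\mid b_k>0\}.\]
By Lusztig \cite[\S2 and Theorem 8.7]{Lus94}, these sets do not depend on the word, and
\[\cO:=\sN^+_{>0}\,o^-=\sN^-_{>0}\,o^+.\]
Applying $\dagger$ gives $s\cO=(\sN^+_{>0})^{-1}o^-$. The set $\cO$ is $\sA$-invariant. Its translates by $\sT/\sA$ are disjoint: the translate containing $po^-$, for $p\in\sN^+$, is determined by the signs of the $e_i$-components of $\log p$.

Let $\Lambda$ be the set of dominant weights in the root lattice. For $\lambda\in\Lambda$ let $\sV_\lambda$ be the irreducible $\sG$-module of highest weight $\lambda$. We need the following properties of canonical bases, with the quantum parameter specialized to $1$.

\begin{theorem}[{Lusztig \cite[14.4.3, 14.4.11, 14.4.13, 21.1.2]{Lus93}}]\label{thm.lusztig}
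Suppose $\fg$ is simply laced. The enveloping algebras of $\fn^\pm$ have bases $\bB^\pm$ of weight vectors, containing $1$ and the $e_i$ (resp.\ the $f_i$), such that:
\begin{enumerate}
\item a product of elements of $\bB^\pm$ is a nonnegative combination of elements of $\bB^\pm$;
\item the anti-isomorphism given by $e_i\mapsto f_{i^*}$ maps $\bB^+$ onto $\bB^-$;
\item each $\sV_\lambda$ has a basis $\bB_\lambda$, a highest weight vector $v^+_\lambda$ and a lowest weight vector $v^-_\lambda$ such that, for both signs, $b\mapsto bv_\lambda^\mp$ is a bijection from $\{b\in\bB^\pm\mid bv_\lambda^\mp\neq0\}$ onto $\bB_\lambda$.
\end{enumerate}
\end{theorem}

Matrices and coordinates in $\sV_\lambda$ always refer to $\bB_\lambda$. By (1) and (3), every element of $\bB^\pm$ acts by a nonnegative matrix. For $p\in\sN^\pm$ let $\kappa_\lambda(p)$ be the $v^\pm_\lambda$-coordinate of $pv_\lambda^\mp$.

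\begin{lemma}\label{lem.monomial}
Suppose $\fg$ is simply laced. For any reduced word for $\omega_0$, both $\kappa_\lambda(x_{i_1}(a_1)\cdots x_{i_N}(a_N))$ and $\kappa_\lambda(y_{i_1}(a_1)\cdots y_{i_N}(a_N))$ are monomials in the $a_k$ with positive coefficient.
\end{lemma}
\begin{proof}
They are polynomials with nonnegative coefficients. For nonzero complex $a_k$ the first product lies in the open double coset of the lower Borel subgroup, since the word is reduced. Hence it sends $v^-_\lambda$ to a vector with nonzero $v^+_\lambda$-coordinate. A polynomial without zeros on $(\mathbb C^*)^N$ is a monomial. The second case is symmetric.
\end{proof}

\subsection{Anosov representations}\label{sec.anosov}

In this subsection $\Gamma$ is any non-elementary word hyperbolic group. Let $\bdry^{(2)}$ be the space of pairs of distinct boundary points and let $\cflow=\bdry^{(2)}\times\R$, with the translation flow $\phi_t$. We write $p_+$ and $p_-$ for the first two coordinates of $p\in\cflow$. By \cite{Gro,Min}, the action of $\Gamma$ on $\bdry^{(2)}$ lifts to a proper cocompact action on $\cflow$ commuting with the flow. Moreover, $\cflow$ is equivariantly quasi-isometric to $\Gamma$, and the flow lines are uniform quasi-geodesics running from $p_-$ to $p_+$. We put $\flow=\Gamma\backslash\cflow$. An element $\gamma$ of infinite order translates the line over $(\gamma_+,\gamma_-)$ by some $t_\gamma>0$. For a closed surface group we use the geodesic flow of a hyperbolic metric.

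We will use three standard consequences of hyperbolicity.
\begin{enumerate}
\item[(H1)] If $p_+=q_+$, there is a compact set $D\subset\cflow$ such that for every $t\geq0$ some translate of $D$ contains both $\phi_tp$ and a point $\phi_{t'}q$ with $0\leq t'=O(1+t)$. The same holds in negative time if $p_-=q_-$.
\item[(H2)] If $p_n\to p$, $t_n\to\pm\infty$ and $\gamma_n^{-1}\phi_{t_n}p_n$ stays in a compact set, then $\gamma_n\to p_\pm$.
\item[(H3)] If $\gamma_n\to a\in\bdry$ and $\gamma_n^{-1}\to b\in\bdry$, then $\gamma_nz\to a$ locally uniformly in $z\neq b$. If also $a\neq b$, then $\gamma_n$ eventually has infinite order, and its attracting and repelling points tend to $a$ and $b$.
\end{enumerate}

\begin{definition}\label{def.split}
A \emph{neutral splitting} for $\rho:\Gamma\to\GL(\sV)$ consists of a vector space $\sV^0$, subspaces $\sV^\pm_x\subset\sV^{\pm,0}_x\subset\sV$, and linear maps $\nu^\pm_x:\sV^{\pm,0}_x\to\sV^0$ with kernel $\sV_x^\pm$. These depend continuously on $x\in\bdry$, the subspaces are equivariant, and $\nu^\pm_{\gamma x}\circ\rho(\gamma)=\nu^\pm_x$. We further require the following.
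\begin{enumerate}
\item For $p\in\cflow$ put $\sV^0_p=\sV^{+,0}_{p_+}\cap\sV^{-,0}_{p_-}$. Then $\sV=\sV^+_{p_+}\oplus\sV^0_p\oplus\sV^-_{p_-}$, and $\nu^+_{p_+}$, $\nu^-_{p_-}$ restrict to the same isomorphism $\sV_p^0\to\sV^0$.
\item There are continuous equivariant norms $\|\cdot\|_p$ on $\sV$ and $C,c>0$ with $\|v\|_{\phi_{\pm t}p}\leq Ce^{-ct}\|v\|_p$ for all $v\in\sV^\pm_{p_\pm}$ and $t\geq0$.
\end{enumerate}
We let $\pi^+_p,\pi^0_p,\pi^-_p$ be the projections of the splitting in (1), and $\nu^*_p:\sV\to\sV^0$ the common linear extension of $\nu^+_{p_+}$ and $\nu^-_{p_-}$. They depend only on $(p_+,p_-)$.
\end{definition}

\begin{remark}\label{rem.examples}
In \cite[\S\S2.2, 3.1]{Gh} one has a non-swinging representation $\tR$ of $\sG$ on $\sV=\sV^+\oplus\sV^0\oplus\sV^-$, and a homomorphism $\Gamma\to\sG$ which is Anosov for the stabilizers $\sP^\pm$ of $\sV^\pm$. The groups $\sP^\pm$ act trivially on $(\sV^\pm\oplus\sV^0)/\sV^\pm$. If the limit maps send $p_\pm$ to $g\sP^\pm$, a neutral splitting is given by translating the decomposition by $\tR(g)$ and setting $\nu^*_p=\pi_0\tR(g)^{-1}$, where $\pi_0$ is the projection to $\sV^0$.

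We apply these formulas in two cases. The first is a Borel Anosov representation acting on $\fg=\fn^+\oplus\fa\oplus\fn^-$. Here (2) is the definition of the Anosov property. The second is a cocompact Fuchsian group acting through any finite dimensional representation of $\SL_2(\R)$ or $\PSL_2(\R)$, decomposed according to the sign of the weights.
\end{remark}

\subsection{Hitchin representations}

Now let $\Gamma=\pi_1(\Sigma)$, and let $\cT(\Sigma)$ be the Teichm\"uller space. We represent its points by holonomies $j:\Gamma\to\PSL_2(\R)$, with length functions $\ell_j$. A representation $\rho:\Gamma\to\sG$ is \emph{Fuchsian} if it is conjugate to some $\iota\circ j$, and \emph{Hitchin} if it can be deformed to a Fuchsian one. We define
\[L_\rho(\gamma)=\frac2d\,\varphi\big(\tJd(\rho(\gamma))\big),\qquad\text{so that}\qquad L_{\iota\circ j}=\ell_j.\]
We view $l=(x,y)\in\bdry^{(2)}$ as an oriented geodesic and write $\bar l=(y,x)$. Let $I(l)=I(x,y)$ be the open arc of the oriented circle $\bdry$ going from $y$ to $x$. In the upper half plane, $I(\infty,0)$ is the positive real axis.

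\begin{theorem}[{\cite{Lab06}, \cite[Theorem 1.15]{FG}; see also \cite[\S6]{GW}}]\label{thm.positive}
A Hitchin representation $\rho$ is Borel Anosov, and its limit map $\xi_\rho$ is positive: whenever $z\in I(x,y)$ and $w\in I(y,x)$, there are $g\in\sG$, $p\in\sN^+_{>0}$ and $q\in\sN^-_{>0}$ with
\[(\xi_\rho(x),\xi_\rho(w),\xi_\rho(y),\xi_\rho(z))=g\,(o^+,\,p^{-1}o^-,\,o^-,\,qo^+).\]
\end{theorem}

In particular, for $\gamma\neq e$ the element $\rho(\gamma)$ is loxodromic, with attracting flag $\xi_\rho(\gamma_+)$. We define the set of \emph{positive frames} of $(x,y)$ by
\[\sF_\rho(x,y)=\{g\in\sG\mid go^+=\xi_\rho(x),\ go^-=\xi_\rho(y),\ \xi_\rho(I(x,y))\subset g\cO\}.\]

\begin{lemma}\label{lem.frames}
This defines a continuous equivariant map $\sF_\rho:\bdry^{(2)}\to\sG/\sA$, and $\sF_\rho(\bar l)=\sF_\rho(l)s$. Moreover, let $g\in\sF_\rho(x,y)$. If $\xi_\rho(z)=gpo^-$ with $p\in\sN^+$, then $gp\in\sF_\rho(x,z)$. If $\xi_\rho(z)=gqo^+$ with $q\in\sN^-$, then $gq\in\sF_\rho(z,y)$.
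\end{lemma}
\begin{proof}
In Theorem \ref{thm.positive}, the coset $g\sT$ is determined by $(x,y)$. Each of the conditions $\xi_\rho(z)\in g\cO$ and $\xi_\rho(w)\in gs\cO$ then determines $g\sA$. So $g\sA$ depends on neither $w$ nor $z$. Hence $\sF_\rho(x,y)=g\sA$ and $\sF_\rho(y,x)=gs\sA$. Equivariance is clear. Continuity holds because the signs which distinguish the translates of $\cO$ are locally constant.

For $z\neq x$ write $\xi_\rho(z)=gp(z)o^-$ with $p(z)\in\sN^+$. The maps $z\mapsto gp(z)\sA$ and $z\mapsto\sF_\rho(x,z)$ lift the same map through the covering $\sG/\sA\to\sG/\sT$, and they agree at $y$. So they agree on the connected set $\bdry\setminus\{x\}$. The last assertion is symmetric.
\end{proof}

\section{Affine deformations}\label{sec.affine}

In this section $\Gamma$ is non-elementary hyperbolic, $\rho:\Gamma\to\GL(\sV)$ has a neutral splitting, and $u:\Gamma\to\sV$ is a cocycle. We write $\gamma\cdot v=\rho(\gamma)v+u(\gamma)$.

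\subsection{Neutralized sections}

The next lemma comes from \cite{GLM}, \cite{GT} and \cite[\S3.1]{Gh}. We include the proof in our setting.

\begin{lemma}\label{lem.section}
There is a continuous map $\sigma:\cflow\to\sV$ with $\sigma(\gamma p)=\gamma\cdot\sigma(p)$, such that $\sigma(p)-\sigma(q)\in\sV^{\pm,0}_{p_\pm}$ whenever $p_\pm=q_\pm$. Given a continuous equivariant map $\sigma_1:\cflow\to\sV$, we may arrange that $\nu^*_p\sigma(p)=\nu_p^*\sigma_1(p)$ for all $p$.
\end{lemma}
\begin{proof}
A map $\sigma_1$ exists by a partition of unity argument. By cocompactness, the three projections have bounded norm, and $\|\sigma_1(\phi_tp)-\sigma_1(p)\|_p$ is bounded for $|t|\leq1$. So by Definition \ref{def.split}(2) the limits in
\[\sigma(p)=\pi^0_p\sigma_1(p)+\lim_{t\to+\infty}\pi^-_p\sigma_1(\phi_tp)+\lim_{t\to+\infty}\pi^+_p\sigma_1(\phi_{-t}p)\]
exist locally uniformly. The map $\sigma$ is continuous and equivariant, and $\sigma(\phi_tp)-\sigma(p)\in\sV^0_p$. On $\sV^0_p$ the norm $\|v\|_p$ is uniformly comparable to a fixed norm of $\nu_p^*v$. Hence $\|\sigma(\phi_tp)-\sigma(p)\|_{\phi_tp}=O(1+|t|)$.

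If $p_+=q_+$, then (H1) gives $\|\sigma(p)-\sigma(q)\|_{\phi_tp}=O(1+t)$ for $t\geq0$. A nonzero component in $\sV^-_{p_-}$ would grow exponentially, so $\sigma(p)-\sigma(q)\in\sV^{+,0}_{p_+}$. The other case is symmetric.
\end{proof}

\subsection{Margulis invariants}

For $\gamma$ of infinite order and $p=(\gamma_+,\gamma_-,0)$, the \emph{Margulis invariant} is
\begin{equation}\label{eq.margulis}
\tM(\gamma)=\tM_u(\gamma)=\nu^*_p(u(\gamma))=\nu_p^*(\gamma\cdot v-v)\qquad\text{for any }v\in\sV.
\end{equation}
It is linear in $u$ and vanishes on coboundaries. We let $\MSpec(\rho,u)$ be the closure of the set of all $\tM(\gamma)/t_\gamma$. Replacing $t_\gamma$ by a comparable length, as in \cite{Gh}, does not affect whether this set contains $0$.

For the adjoint action of a Borel Anosov representation, we have $\tM(\gamma)=\pi_0(\tAd_h^{-1}u(\gamma))$, where $h\in\sG$ sends $o^\pm$ to the attracting and repelling flags of $\rho(\gamma)$. Therefore
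\begin{equation}\label{eq.phiM}
\varphi(\tM(\gamma))=\tB(\tAd_hH,u(\gamma)).
\end{equation}
If $\rho_t$ is a smooth path of such representations with tangent cocycle $u_t(\gamma)=\dot\rho_t(\gamma)\rho_t(\gamma)^{-1}$, then
\begin{equation}\label{eq.derivative}
\tM_{u_t}(\gamma)=\frac{d}{dt}\tJd(\rho_t(\gamma)).
\end{equation}
This is \cite[Proposition 4.2.4]{Gh} (see also \cite{GM,Sam}). It follows by differentiating $\rho_t(\gamma)=h_tm\exp(\tJd(\rho_t(\gamma)))h_t^{-1}$, where $m\in\sT$ has finite order.

We return to the general case and put
\[\tm(p,t)=\nu^*_p\big(\sigma(\phi_tp)-\sigma(p)\big).\]
This descends to a continuous function on $\flow\times\R$, and $\tm(p,t+t')=\tm(p,t)+\tm(\phi_tp,t')$. For a flow invariant probability measure $\mu$ on $\flow$ we set, following \cite{Lab01,GLM},
\[\tM(\mu)=\int\tm(p,1)\,d\mu(p).\]
The function $t\mapsto\int\tm(p,t)\,d\mu$ is continuous and additive, so it equals $t\,\tM(\mu)$. In particular $\tM(\mu_\gamma)=\tM(\gamma)/t_\gamma$ for the measure $\mu_\gamma$ carried by the closed orbit of $\gamma$.

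The next lemma transfers $\tm$ to the boundary.

\begin{lemma}\label{lem.boundary}
There are continuous maps $\beta^\pm:\cflow\to\sV^0$ and $\tc^\pm:\Gamma\times\bdry\to\sV^0$ such that
\begin{equation}\label{eq.beta}
\beta^\pm(\phi_tp)-\beta^\pm(p)=\tm(p,t),\qquad \beta^\pm(\gamma p)-\beta^\pm(p)=\tc^\pm(\gamma,p_\pm).
\end{equation}
We have $\tc^\pm(\gamma\eta,x)=\tc^\pm(\gamma,\eta x)+\tc^\pm(\eta,x)$. Moreover, $\tc^+(\gamma,x)-\tc^-(\gamma,y)$ is bounded as long as $(x,y)$ and $(\gamma x,\gamma y)$ stay in a compact subset of $\bdry^{(2)}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem.section}, the affine space $\sigma(p)+\sV^{\pm,0}_{p_\pm}$ depends only on $x=p_\pm$, continuously and equivariantly. Using a partition of unity, choose a point $\sigma^\pm(x)$ in it depending continuously on $x$. Put
\[\beta^\pm(p)=\nu^\pm_{p_\pm}\big(\sigma(p)-\sigma^\pm(p_\pm)\big),\qquad\tc^\pm(\gamma,x)=\nu^\pm_{\gamma x}\big(\gamma\cdot\sigma^\pm(x)-\sigma^\pm(\gamma x)\big).\]
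These satisfy \eqref{eq.beta}, which implies the cocycle identity. The difference $\beta^+-\beta^-$ is flow invariant, so it is a continuous function on $\bdry^{(2)}$. By \eqref{eq.beta}, its values at $(\gamma x,\gamma y)$ and $(x,y)$ differ by $\tc^+(\gamma,x)-\tc^-(\gamma,y)$.
\end{proof}

\section{Length functions}\label{sec.length}

In this section $\Gamma=\pi_1(\Sigma)$. In subsections \ref{sec.paths}--\ref{sec.shear} we assume that $\fg$ is simply laced.

\subsection{Convex paths}\label{sec.paths}

A function $f:[0,1]\to[0,\infty)$ is \emph{log-convex} if
\[f((1-\theta)t+\theta t')\leq f(t)^{1-\theta}f(t')^\theta\qquad\text{for all }t,t'\text{ and }0<\theta<1.\]
This class is closed under products, pointwise limits and, by H\"older's inequality, sums. We call the functions $t\mapsto e^{a+bt}$ \emph{log-affine}.

Let $\cG$ be the group of smooth paths $[0,1]\to\sG$ under pointwise multiplication. We consider three subsets of $\cG$:
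\begin{itemize}
\item the group $\cA$ of paths $t\mapsto\exp(X+tY)$ with $X,Y\in\fa$;
\item the group $\cB$ of products $\bp\ba$, where $\bp$ takes values in $\sN^+$ and $\ba\in\cA$;
\item the set $\cC$ of paths whose matrix entries in $\sV_\lambda$ are log-convex for every $\lambda\in\Lambda$.
\end{itemize}
The set $\cC$ is a semigroup which contains $\cA$ and is closed in $\cG$ under pointwise limits. The constant path $s$ normalizes $\cA$.

\begin{lemma}\label{lem.C}
\begin{enumerate}
\item If $\bg\in\cC$ and $\lambda\in\Lambda$, then $\lambda(\tJd(\bg(t)))$ is convex in $t$.
\item Suppose $\bp\in\cG$ takes values in $\sN^\pm$, and the coordinates of $\bp v^\mp_\lambda$ are log-convex for all $\lambda\in\Lambda$. Then $\bp$ and $\bp^\dagger$ belong to $\cC$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first part is Kingman's argument \cite{Kin}. The sum of the entries of $\bg^k$ in $\sV_\lambda$ is log-convex, and its $k$-th root tends to the spectral radius $e^{\lambda(\tJd(\bg))}$.

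For the second part, expand the exponential series to write $\bp=\sum_{b\in\bB^\pm}\bp_b\,b$ in the completed enveloping algebra. The coordinates of $\bp v^\mp_\lambda$ are the $\bp_b$ with $bv_\lambda^\mp\neq0$. Any given $b$ satisfies this condition when $\lambda$ is a large multiple of $\varphi$. So every $\bp_b$ is log-convex. By Theorem \ref{thm.lusztig}(2), the same holds for the coefficients of $\bp^\dagger$. On each $\sV_\lambda$ the elements of $\bB^+\cup\bB^-$ act by nonnegative matrices, only finitely many of which are nonzero. The claim follows.
\end{proof}

Fix two Hitchin representations $\rho_0$ and $\rho_1$. An \emph{interpolation} of $l\in\bdry^{(2)}$ is a coset $\bg\cA\subset\cG$ with $\bg(0)\in\sF_{\rho_0}(l)$ and $\bg(1)\in\sF_{\rho_1}(l)$. Evaluation at the endpoints maps such a coset bijectively onto $\sF_{\rho_0}(l)\times\sF_{\rho_1}(l)$. This has the following consequence.
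\begin{enumerate}
\item[(I)] If $\bF$ and $\bF'$ are interpolations of $l$ and $\gamma l$, there is a unique $\bh\in\cG$ going from $\rho_0(\gamma)$ to $\rho_1(\gamma)$ with $\bh\bF=\bF'$.
\end{enumerate}

\begin{definition}
Let $\cL\subset\bdry^{(2)}$ be invariant under $l\mapsto\bar l$. A family of interpolations $\bF(l)$, $l\in\cL$, is \emph{convex} if
\begin{enumerate}
\item[(C1)] $\bF(\bar l)=\bF(l)s$;
\item[(C2)] $\bF(l)^{-1}\bF(l')\subset\cC$ whenever $I(l')\subset I(l)$;
\item[(C3)] $\bF(l)^{-1}\bF(l')\subset\cB$ whenever $l$ and $l'$ have the same first coordinate.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem.triangle}
Any interpolation of one oriented side of an ideal triangle extends to a convex family on its six oriented sides.
\end{lemma}
\begin{proof}
Using (C1), we may assume that we are given an interpolation $\bg\cA$ of $(x,y)$ and that the third vertex $z$ lies in $I(x,y)$. For $i=0,1$ write $\xi_{\rho_i}(z)=\bg(i)p_io^-$ with $p_i\in\sN^+_{>0}$. Join $p_0$ to $p_1$ by
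\[\bp(t)=x_{i_1}(a_1(t))\cdots x_{i_N}(a_N(t)),\qquad a_k\text{ log-affine}.\]
Then $\bp,\bp^\dagger\in\cC$. Define smooth paths $\bq$ in $\sN^-_{>0}$ and $\br$ in $\sN^+_{>0}$ by $\bq o^+=\bp o^-$ and $\br o^-=\bp^\dagger o^+$. Comparing extremal coordinates, we get
\[\bq v^+_\lambda=\kappa_\lambda(\bp)^{-1}\,\bp v_\lambda^-,\qquad\br v^-_\lambda=\kappa_\lambda(\bp^\dagger)^{-1}\,\bp^\dagger v^+_\lambda.\]
Both scalar factors are log-affine by Lemma \ref{lem.monomial}. So Lemma \ref{lem.C}(2) shows that $\bq,\bq^\dagger,\br,\br^\dagger\in\cC$.

Set $\bF(x,z)=\bg\bp\cA$ and $\bF(z,y)=\bg\bq\cA$, and treat the opposite orientations by (C1). These are interpolations by Lemma \ref{lem.frames}. There are six pairs with $I(l')\subsetneq I(l)$. With $\bb=s\bp^{-1}\bq$, the double cosets $\bF(l)^{-1}\bF(l')$ are represented as follows:
\[\begin{array}{c|cccccc}
l&(x,y)&(y,z)&(z,x)&(x,y)&(y,z)&(z,x)\\
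l'&(x,z)&(y,x)&(z,y)&(z,y)&(x,z)&(y,x)\\ \hline
&\bp&\bq^\dagger&\bb&\bq&\bb^\dagger&\bp^\dagger
\end{array}\]
Condition (C3) concerns the first three columns. It therefore suffices to prove that $\bb\in\br\cA$.

We have $\bb o^+=o^+$ and $\bb o^-=\bp^\dagger o^+=\br o^-$. Hence $\bb=\br\ba$ for a path $\ba$ in $\sT$. Apply Lemma \ref{lem.frames} to the frame $(\bg\bp s)(0)\in\sF_{\rho_0}(z,x)$ and the point $y$. It gives $(\bg\bp s\br)(0)\in\sF_{\rho_0}(z,y)$. This coset also contains $(\bg\bq)(0)=(\bg\bp s\br\ba)(0)$. So $\ba(0)\in\sA$, and $\ba$ takes values in $\sA$. Finally,
\[e^{\lambda(\log\ba)}v_\lambda^+=\bb v^+_\lambda=\kappa_\lambda(\bp)^{-1}sv^-_\lambda.\]
Thus $\lambda(\log\ba)$ is affine for all $\lambda\in\Lambda$. As $\Lambda$ spans $\fa^*$, we conclude that $\ba\in\cA$.
\end{proof}

\subsection{Convexity of lengths}\label{sec.convex}

Give $\Sigma$ an auxiliary hyperbolic metric. Let $c$ be an oriented non-separating simple closed geodesic, represented by $\delta\in\Gamma$. Take an ideal triangulation of the twice punctured surface $\Sigma\setminus c$, and spin its edges around $c$ in the direction of $c$ on both sides. We obtain a maximal geodesic lamination made of $c$ and finitely many isolated leaves. Let $\cL\subset\bdry^{(2)}$ be the set of oriented leaves of its lift to the universal cover.

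Each vertex of a complementary triangle is the attracting point $\eta_+$ of a conjugate $\eta$ of $\delta$. The leaves ending at $\eta_+$ are the axis of $\eta$ and two bi-infinite $\eta$-invariant fans of isolated leaves, one on each side of the axis. The axis is the only leaf ending at $\eta_-$.

We let $\ba_\delta\in\cA$ be the path
\[\ba_\delta(t)=\exp\big((1-t)\tJd(\rho_0(\delta))+t\,\tJd(\rho_1(\delta))\big)\in\exp\fa^{++}.\]

\begin{proposition}\label{prop.path}
After conjugating $\rho_1$, there are a homomorphism $\brho:\Gamma\to\cG$, that is, a smooth path of representations $\rho_t$, going from $\rho_0$ to $\rho_1$, and a $\brho$-equivariant convex family $\bF$ on $\cL$. Moreover, for every conjugate $\eta$ of $\delta$,
\begin{equation}\label{eq.closed}
\brho(\eta)=\bh\ba_\delta\bh^{-1}\qquad\text{for all }\bh\in\bF(\eta_+,\eta_-).
\end{equation}
\end{proposition}
\begin{proof}
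Let $R$ be a component of the complement of the lifts of $c$, and let $\Gamma_R$ be its stabilizer.

\emph{Step 1: the isolated leaves in $R$.} The triangles in $R$ are the vertices of a trivalent tree, on which $\Gamma_R$ acts freely with finite quotient. Choose a subtree containing exactly one triangle of each orbit. These triangles form an ideal polygon whose sides are paired by a free basis of $\Gamma_R$.

Conjugate $\rho_1$ so that $\sF_{\rho_0}$ and $\sF_{\rho_1}$ agree on one oriented side. That side then has an interpolation. Extend it over the polygon, one triangle at a time, by Lemma \ref{lem.triangle}. Define $\brho$ on the side pairings by (I). This gives $\brho:\Gamma_R\to\cG$ with the required endpoints, and $\bF$ extends equivariantly to all isolated leaves in $R$.

The family is convex on each triangle. Two leaves as in (C2) are joined by a finite nested chain of leaves in which consecutive ones bound a common triangle. Two leaves as in (C3) are joined by a finite part of a fan. So the family is convex.

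\emph{Step 2: the boundary of $R$.} Let $(\eta_+,\eta_-)$ be a boundary leaf of $R$, with $\eta\in\Gamma_R$ conjugate to $\delta$ in $\Gamma$. Choose an isolated leaf $l=(\eta_+,y)$ in $R$ and $\bg\in\bF(l)$. By (C3) we have $\bg^{-1}\brho(\eta)\bg=\bp\ba$, with $\bp$ a path in $\sN^+$ and $\ba\in\cA$. At $t=0$ and $t=1$ this element has attracting flag $o^+$. Hence $\ba$ has the same endpoints as $\ba_\delta$, and so $\ba=\ba_\delta$.

The map $(r,a)\mapsto rar^{-1}$ is a diffeomorphism from $\sN^+\times\exp\fa^{++}$ onto $\sN^+\exp\fa^{++}$. So $\bp\ba=\br\ba\br^{-1}$ for a smooth path $\br$ in $\sN^+$. As $k\to+\infty$, we have the pointwise convergence
\begin{equation}\label{eq.limit}
\bF(\eta^{-k}l)\ni\brho(\eta)^{-k}\bg\ba^k=\bg\br\,(\ba^{-k}\br^{-1}\ba^k)\longrightarrow\bg\br.
\end{equation}
Since $\eta^{-k}l\to(\eta_+,\eta_-)$ and $\sF_{\rho_0},\sF_{\rho_1}$ are continuous, $\bF(\eta_+,\eta_-):=\bg\br\cA$ is an interpolation. It satisfies \eqref{eq.closed}, so it is fixed by the stabilizer $\langle\eta\rangle$ of the leaf.

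The boundary leaves of $R$ form two $\Gamma_R$-orbits. We make this construction for one leaf in each, say the axes of $\eta$ and $\eta'$, and extend by equivariance and (C1). Condition (C3) persists because $\br\in\cB$.

For (C2), let $I(l')\subsetneq I(l)$, where one or both of $l,l'$ are boundary leaves. Replace each boundary leaf by its approximations from \eqref{eq.limit}, multiplied on the right by $s$ if the orientation is reversed. This slightly moves an endpoint which is not shared with the other leaf. So the inclusion of arcs still holds for large $k$. Now (C2) follows from Step 1, because $\cC$ is closed under pointwise limits.

\emph{Step 3: gluing.} Choose $\zeta\in\Gamma$ with $\zeta\eta\zeta^{-1}=\eta'$. Then $\Gamma$ is the HNN extension of $\Gamma_R$ with stable letter $\zeta$ and this relation. Use (I) to define $\brho(\zeta)$ so that it sends $\bF(\eta_+,\eta_-)$ to $\bF(\eta'_+,\eta'_-)$. By \eqref{eq.closed} the relation is respected. Hence $\brho$ extends to $\Gamma$, and $\bF$ extends equivariantly to $\cL$.

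Only finitely many lifts of $c$ lie between two given leaves. Inserting them, with suitable orientations, reduces (C2) and (C3) to pairs of leaves in the closure of one translate of $R$. These were treated in Steps 1 and 2.
\end{proof}

The representations $\rho_t$ are deformations of $\rho_0$, so they are all Hitchin.

\begin{theorem}\label{thm.convex}
Along the path of Proposition \ref{prop.path}, the function $t\mapsto\lambda(\tJd(\rho_t(\gamma)))$ is convex for all $\gamma\in\Gamma$ and $\lambda\in\Lambda$. In particular, $t\mapsto L_{\rho_t}(\gamma)$ is convex.
\end{theorem}
\begin{proof}
Let $\gamma\neq e$. As the lamination is maximal, the axis of $\gamma$ either is a leaf or crosses a leaf. In both cases there is $l\in\cL$ with $I(\gamma l)\subset I(l)$. For $\bg\in\bF(l)$, condition (C2) gives $\bg^{-1}\brho(\gamma)\bg\in\cC$. Now apply Lemma \ref{lem.C}(1), and note that $\varphi\in\Lambda$.
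\end{proof}

\subsection{Cross ratios and shears}\label{sec.shear}

Write $v^\pm=v^\pm_\varphi$. The module $\sV_\varphi$ is self-dual, so it has an invariant bilinear form with $\langle v^+,v^-\rangle=1$. The form is symmetric, because $\langle v^+,sv^+\rangle=\langle sv^+,v^+\rangle\neq0$. A \emph{lift} of a flag $o=go^+$ is a nonzero vector $\hat o\in\R gv^+$. Lifts of transverse flags have nonzero pairing. By a \emph{ratio} we mean a function of finitely many pairwise transverse flags of the form
\[\sum_{k<k'}c_{kk'}\log|\langle\hat o_k,\hat o_{k'}\rangle|\]
which does not depend on the lifts. Ratios are $\sG$-invariant. When a Hitchin representation $\rho$ is understood, $\hat x$ denotes a lift of $\xi_\rho(x)$.

We call $\sS o^+\cong\R\cup\{\infty\}$ the \emph{principal circle}. The vector $v^+$ generates an irreducible $\sS$-module of highest weight $d$. Hence points of the principal circle have lifts such that, up to a common constant factor,
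\begin{equation}\label{eq.veronese}
|\langle\hat x,\hat y\rangle|=|x-y|^d,\qquad|\langle\hat x,\hat\infty\rangle|=1\qquad(x,y\in\R).
\end{equation}
The next lemma is the reason for our choice of $\varphi$.

\begin{lemma}\label{lem.normal}
At a tuple $(o_k)$ of distinct points of the principal circle, the differential of any ratio vanishes on all tangent vectors $(X_k\cdot o_k)$ with $X_k\in\fs^\perp$.
\end{lemma}
\begin{proof}
It suffices to see that $\langle X\hat o,\hat o'\rangle=0$ for $X\in\fs^\perp$ and distinct $o,o'$ on the principal circle. The group $\sS$ preserves $\fs^\perp$ and is transitive on such pairs. So we may take $(\hat o,\hat o')=(v^+,v^-)$. Then $\langle Xv^+,v^-\rangle=\varphi(\pi_0X)=\tB(H,X)=0$.
\end{proof}

\begin{proposition}\label{prop.weak}
Let $\rho$ be Hitchin and let $\delta\in\Gamma$ represent a non-separating simple closed curve. Then there is $j\in\cT(\Sigma)$ with $\ell_j\leq L_\rho$ on $\Gamma$ and $\ell_j(\delta)=L_\rho(\delta)$.
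\end{proposition}
\begin{proof}
We use the lamination of subsection \ref{sec.convex}.

\emph{Step 1: the choice of $j$.} A \emph{corner} $k=(x;y,z)$ is a triangle of the lifted lamination with a distinguished vertex $x$. For two corners $k,k'$ at the same vertex $x$, using the same lift $\hat x$ for both, put
\[\Theta_\rho(k,k')=h(k')-h(k),\qquad\text{where}\quad h(x;y,z)=\frac1d\log\left|\frac{\langle\hat y,\hat z\rangle}{\langle\hat x,\hat y\rangle\langle\hat x,\hat z\rangle}\right|.\]
This is a ratio. If $\rho=\iota\circ j$ and $x=\infty$, then by \eqref{eq.veronese} it is the logarithm of the quotient of the Euclidean widths of the two triangles.

Let $l=(x,y)$ be an isolated leaf whose adjacent triangles have third vertices $z\in I(l)$ and $w\in I(\bar l)$. Its \emph{shear} is
\[\theta_l(\rho)=\Theta_\rho\big((x;y,w),(x;y,z)\big)=\frac1d\log\left|\frac{\langle\hat y,\hat z\rangle\langle\hat x,\hat w\rangle}{\langle\hat x,\hat z\rangle\langle\hat y,\hat w\rangle}\right|.\]
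It depends only on the unoriented image of $l$ in $\Sigma$. Next fix corners $k_+$ and $k_-$ at $\delta_+$, with $k_+$ on the side of the axis bounded by $I(\delta_+,\delta_-)$ and $k_-$ on the other side. Put $\theta_c(\rho)=\Theta_\rho(k_-,k_+)$. Let $\theta(\rho)$ be the vector formed by the finitely many shears and $\theta_c(\rho)$.

Let $\theta_\pm$ be the sum of the shears over all ends of leaves in $\Sigma$ which spiral towards $c$ on the side of $k_\pm$. Telescoping along the two fans gives $\Theta_\rho(k_\pm,\delta k_\pm)=\pm\theta_\pm(\rho)$. On the other hand, $\rho(\delta)$ preserves the form and multiplies $\hat\delta_+$ by a number of modulus $e^{\varphi(\tJd(\rho(\delta)))}$. This gives $\Theta_\rho(k_\pm,\delta k_\pm)=L_\rho(\delta)$. Thus
\begin{equation}\label{eq.cone}
\theta_+(\rho)=-\theta_-(\rho)=L_\rho(\delta)>0.
\end{equation}

On $\cT(\Sigma)$ the functions $\theta_l$ are the classical shears. They give coordinates for the hyperbolic structures with geodesic boundary on the surface cut along $c$, the boundary lengths being $\theta_+$ and $-\theta_-$. A twist along $c$ fixes the shears and changes $\theta_c$ at unit speed. Therefore $j\mapsto\theta(\iota\circ j)$ is a diffeomorphism from $\cT(\Sigma)$ onto the cone $\{\theta_+=-\theta_->0\}$. These are Thurston's shear coordinates; see \cite{Bon}, or \cite{BD} with $n=2$. We define $j$ by
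\[\theta(\iota\circ j)=\theta(\rho).\]
By \eqref{eq.cone} we have $\ell_j(\delta)=L_\rho(\delta)$.

\emph{Step 2: $\theta$ is constant along the convex path.} Apply Proposition \ref{prop.path} to $\rho_0=\iota\circ j$ and $\rho_1=\rho$. For a vertex $x$, choose $l\in\cL$ with first coordinate $x$ and $\bg\in\bF(l)$, and put $\hat x(t)=\bg(t)v^+$. By (C3), other choices multiply $\hat x$ by a log-affine function. By \eqref{eq.closed}, $\hat x(t)$ is a lift of $\xi_{\rho_t}(x)$. For an isolated leaf $(x,y)$ and $\bg\in\bF(x,y)$, the choices $\hat x=\bg v^+$ and $\hat y=\bg sv^+$ have constant pairing. So $\log|\langle\hat x,\hat y\rangle|$ is affine in $t$ for all choices. Hence $\theta(\rho_t)$ is affine in $t$. Its endpoints agree, so it is constant.

\emph{Step 3: the initial velocity.} Let $u=u'+u''$ be the tangent cocycle of the path at $t=0$, decomposed according to $\fg=\fs\oplus\fs^\perp$. Both summands are cocycles. The vector $\theta$ is a smooth function of the attracting flags of the images of finitely many elements $\eta\in\Gamma$. So its derivative at $\rho_0$ is a linear function $D\theta$ on the space of cocycles, and $D\theta(u)=0$ by Step 2.

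We claim that $D\theta(u'')=0$. Write $\rho_0(\eta)=gag^{-1}$ with $g\in\sS$ and $a\in\exp(\R_{>0}H)$. In the direction $u''$, the attracting flag $go^+$ moves with velocity $(\tAd_gY)\cdot go^+$, where $Y\in\fn^-$ is such that $(1-\tAd_a)Y$ is the $\fn^-$-component of $\tAd_g^{-1}u''(\eta)$. The space $\fs^\perp$ is $\sS$-invariant, and $\fn^-$ is the sum of the negative eigenspaces of $H$. Hence $Y$ and $\tAd_gY$ lie in $\fs^\perp$. The claim now follows from Lemma \ref{lem.normal}.

We deduce that $D\theta(u')=0$. Since $H^1(\Gamma,\fs)$ is the tangent space of $\cT(\Sigma)$ at $j$, and $\theta$ is a chart on $\cT(\Sigma)$, the cocycle $u'$ is a coboundary. So $\tM_u=\tM_{u''}$. In \eqref{eq.phiM} we may take $h\in\sS$, and therefore $\varphi(\tM_{u''}(\gamma))=0$ for every $\gamma\neq e$. By \eqref{eq.derivative}, the function $t\mapsto L_{\rho_t}(\gamma)$ has derivative zero at $t=0$. It is convex by Theorem \ref{thm.convex}, so $L_\rho(\gamma)\geq\ell_j(\gamma)$.
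\end{proof}

\begin{proposition}\label{prop.rigid}
If $\rho$ is Hitchin and $L_\rho=\ell_j$ on $\Gamma$ for some $j\in\cT(\Sigma)$, then $\rho$ is conjugate to $\iota\circ j$.
\end{proposition}
\begin{proof}
We first recover cross ratios from lengths, as in \cite{Ben}. On $\sV_\varphi$, the powers $\rho(\gamma)^k$ divided by their top eigenvalue converge to the projection $v\mapsto\langle\hat\gamma_-,v\rangle\hat\gamma_+/\langle\hat\gamma_-,\hat\gamma_+\rangle$. So, if the points $\gamma_\pm,\eta_\pm$ are distinct, continuity of the spectral radius gives
\[\lim_{k\to\infty}\big(L_\rho(\gamma^k\eta^k)-L_\rho(\gamma^k)-L_\rho(\eta^k)\big)=\frac2d\log\left|\frac{\langle\hat\gamma_-,\hat\eta_+\rangle\langle\hat\eta_-,\hat\gamma_+\rangle}{\langle\hat\gamma_-,\hat\gamma_+\rangle\langle\hat\eta_-,\hat\eta_+\rangle}\right|.\]
The pairs $(\gamma_+,\gamma_-)$ are dense in $\bdry^{(2)}$. Hence, for $z\in I(x,y)$ and $w\in I(y,x)$, each of the quantities
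\[P=\left|\frac{\langle\hat w,\hat y\rangle\langle\hat x,\hat z\rangle}{\langle\hat x,\hat w\rangle\langle\hat y,\hat z\rangle}\right|,\qquad Q=\left|\frac{\langle\hat w,\hat z\rangle\langle\hat x,\hat y\rangle}{\langle\hat x,\hat w\rangle\langle\hat y,\hat z\rangle}\right|\]
takes the same value for $\iota\circ j$ and for $\rho$.

By Theorem \ref{thm.positive}, the two quadruples of flags are translates of $(o^+,p_i^{-1}o^-,o^-,q_io^+)$, with $i=0$ for $\iota\circ j$ and $i=1$ for $\rho$. Join them using the paths
\[\bp=x_{i_1}(a_1)\cdots x_{i_N}(a_N),\qquad\bq=y_{i_1}(b_1)\cdots y_{i_N}(b_N),\qquad a_k,b_k\text{ log-affine}.\]
Along this path of quadruples we have $P=\kappa_\varphi(\bp)\kappa_\varphi(\bq)$ and $Q=\langle v^-,\bp\bq v^+\rangle$. The function $P$ is log-affine with equal endpoints, so it is constant.

By \eqref{eq.veronese} and Ptolemy's identity, $Q^{1/d}-P^{1/d}=1$ on cyclically ordered quadruples of the principal circle. By Lemma \ref{lem.normal} and the splitting $\fg=\fs\oplus\fs^\perp$, the whole differential of $Q^{1/d}-P^{1/d}$ vanishes at such quadruples, and so at their $\sG$-translates. Hence $Q'(0)=0$.

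Now $Q$ is a polynomial in the $a_k,b_k$ with nonnegative coefficients. As a function of $t$ it is therefore a positive combination of exponentials. It is convex, with $Q'(0)=0$ and $Q(0)=Q(1)$, so it is constant. From $Q''=0$ we see that each of its monomials is constant. If $i_k=i_m$, then the monomial $a_kb_m$ occurs in $Q$, with coefficient $\varphi(h_{i_k})=2$. Thus
\[a_k(1)/a_k(0)=b_m(0)/b_m(1)\qquad\text{whenever }i_k=i_m.\]
This number depends only on the index $i_k$. Hence some element of $\sA$ conjugates $(p_0,q_0)$ to $(p_1,q_1)$.

We have shown that on any four distinct points, $\xi_\rho$ agrees with a $\sG$-translate of $\xi_{\iota\circ j}$. The stabilizer of $(o^+,o^-,po^-)$ with $p\in\sN^+_{>0}$ is trivial, so the translating element is determined by any three of the points. It follows that $\xi_\rho=g\xi_{\iota\circ j}$ for a single $g\in\sG$. By equivariance and triviality of these stabilizers, $\rho=g(\iota\circ j)g^{-1}$.
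\end{proof}

\subsection{Strict domination}\label{sec.dom}

We use two facts on the Weil--Petersson metric of a closed surface. By Wolpert \cite{Wolp}, any two points of Teichm\"uller space are joined by a geodesic, and the length of any closed curve is strictly convex along it. By Wolf \cite[Theorem 1.1 and Lemma 5.1]{Wolf}, along a geodesic $j_t$ whose velocity corresponds to the holomorphic quadratic differential $\Phi_t$, we have
\begin{equation}\label{eq.wolf}
\frac{d^2}{dt^2}\ell_{j_t}(\gamma)\geq c_0\int_\gamma\|\Phi_t\|^2\,ds.
\end{equation}
Here $c_0>0$ is universal, the norm is the pointwise one, and the integral is over the closed $j_t$-geodesic of $\gamma$, which need not be simple.

\begin{lemma}\label{lem.midpoint}
If $j_0\neq j_1$ in $\cT(\Sigma)$, then there are $j\in\cT(\Sigma)$ and $\varepsilon>0$ with $\ell_j\leq(1-\varepsilon)(\ell_{j_0}+\ell_{j_1})/2$ on $\Gamma$.
\end{lemma}
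\begin{proof}
Let $j_t$, $t\in[0,1]$, be the geodesic from $j_0$ to $j_1$, and put $j=j_{1/2}$. Each $\Phi_t$ has finitely many zeros. By compactness, the integral of $\|\Phi_t\|^2$ over a $j_t$-geodesic segment of unit length has a positive lower bound independent of $t$ and of the segment. Also, the metrics $j_t$ are uniformly bi-Lipschitz to $j$. So the right side of \eqref{eq.wolf} is at least $c_1\ell_j(\gamma)$, with $c_1>0$ independent of $t$ and $\gamma$. Integrating twice gives $(\ell_{j_0}+\ell_{j_1})/2\geq(1+c_1/8)\ell_j$.
\end{proof}

From now on $\fg$ need not be simply laced.

\begin{lemma}\label{lem.fold}
There is a simply laced split adjoint group $\sG'\supset\sG$ with the same $\iota$, whose form $\tB$ and Jordan projection restrict to those of $\sG$. A non-Fuchsian Hitchin representation into $\sG$ is non-Fuchsian and Hitchin in $\sG'$.
\end{lemma}
\begin{proof}
On the factors which are not simply laced, use the foldings $B_n\subset D_{n+1}$, $C_n\subset A_{2n-1}$, $F_4\subset E_6$ and $G_2\subset D_4$. The Chevalley generators of $\fg$ are the sums of those of $\fg'$ over the orbits of a diagram automorphism, and the simple roots of $\fg'$ restrict to those of $\fg$. The long simple roots correspond to the fixed nodes. This gives the first assertion, and shows that Hitchin representations remain Hitchin.

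Suppose that $\rho=\iota'\circ j$ takes values in $\sG$, where $\iota'$ is a $\sG'$-conjugate of $\iota$. By Zariski density, $\iota'$ takes values in $\sG$. Let $(E',H',F')$ be the corresponding triple. After conjugating in $\sG$ we have $H'\in\fa^+$, and then $H'=H$. So $E'=\sum c_ie_i$ and $F'=\sum c'_if_i$ with $c_ic'_i=r_i$. An element of $\sT$ conjugates this triple to $(E,H,F)$. Hence $\rho$ is Fuchsian in $\sG$.
\end{proof}

\begin{theorem}\label{thm.domination}
Let $\rho:\Gamma\to\sG$ be Hitchin and not Fuchsian. Then there are $j\in\cT(\Sigma)$ and $\varepsilon>0$ with $\ell_j\leq(1-\varepsilon)L_\rho$ on $\Gamma$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem.fold} we may assume that $\fg$ is simply laced. Proposition \ref{prop.weak} gives $j_0\in\cT(\Sigma)$ with $\ell_{j_0}\leq L_\rho$. By Proposition \ref{prop.rigid} there is $\gamma\in\Gamma$ with $\ell_{j_0}(\gamma)<L_\rho(\gamma)$.

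By Scott's theorem \cite{Sco}, $\gamma$ lifts to a simple closed curve in a finite cover of $\Sigma$. If this curve separates, pass to a double cover which is nontrivial over both sides. There it lifts to a non-separating simple closed curve. The restriction of $\rho$ to the cover is Hitchin. So Proposition \ref{prop.weak} gives a hyperbolic structure $j_1$ on the cover with $\ell_{j_1}\leq L_\rho$ and $\ell_{j_1}(\gamma)=L_\rho(\gamma)$.

Lift $j_0$ and $j_1$ to a further finite cover $\Sigma'$ which is regular over $\Sigma$. They assign different lengths to a power of $\gamma$, so they are distinct points of $\cT(\Sigma')$. By Lemma \ref{lem.midpoint}, there is $\varepsilon>0$ for which
\[K=\{j\in\cT(\Sigma')\mid\ell_j\leq(1-\varepsilon)L_\rho\text{ on }\pi_1(\Sigma')\}\]
is not empty. The set $K$ is compact and Weil--Petersson convex. It is invariant under the deck group, because $L_\rho$ is invariant under conjugation by $\Gamma$.

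We conclude as in the solution of the Nielsen problem in \cite{Wolp}. The total length of the orbit of a closed curve under the deck group is an invariant strictly convex function. So it has a unique minimum point on $K$. This point is fixed by the deck group, and hence is the lift of some $j\in\cT(\Sigma)$. Every element of $\Gamma$ has a positive power in $\pi_1(\Sigma')$, so the inequality holds on all of $\Gamma$.
\end{proof}

\section{Proper affine actions}\label{sec.proper}

\subsection{A criterion for proper actions}

We return to the setting of Section \ref{sec.affine}. We first show that a bounded number of orbit segments whose contributions to $\tm$ cancel is enough to prevent properness.

\begin{proposition}\label{prop.glue}
Fix $k\geq1$. Suppose that for all $n$ there are $p_{i,n}\in\flow$ and $t_{i,n}\geq0$, $1\leq i\leq k$, such that $\sum_it_{i,n}\to\infty$ while $\sum_i\tm(p_{i,n},t_{i,n})$ stays bounded. Then the affine action of $\Gamma$ on $\sV$ is not proper.
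\end{proposition}
\begin{proof}
Pass to a subsequence and discard the indices $i$ for which $t_{i,n}$ is bounded. We may thus assume that $t_{i,n}\to\infty$ for all $i$. Let $D\subset\cflow$ be a compact set meeting every $\Gamma$-orbit. Lift $p_{i,n}$ so that $\phi_{t_{i,n}}p_{i,n}\in D$, and choose $\gamma_{i,n}$ with $\gamma_{i,n}p_{i,n}\in D$. Let $(x_{i,n},y_{i,n})$ be the image of $p_{i,n}$ in $\bdry^{(2)}$. By \eqref{eq.beta},
\[\tc^-(\gamma_{i,n},y_{i,n})=\tm(p_{i,n},t_{i,n})+O(1).\]
After another extraction, the two sequences of points of $D$ converge. In $\bdry^{(2)}$ we then have limits
\[(x_{i,n},y_{i,n})\to(x_i,b_i),\qquad\gamma_{i,n}(x_{i,n},y_{i,n})\to(a_i,y_i).\]
By (H2), $\gamma_{i,n}\to a_i$ and $\gamma_{i,n}^{-1}\to b_i$.

Suppose $z_n\to z\neq b_i$. By (H3), both $(z_n,y_{i,n})$ and its image under $\gamma_{i,n}$ converge in $\bdry^{(2)}$. So Lemma \ref{lem.boundary} gives
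\begin{equation}\label{eq.step}
\gamma_{i,n}z_n\to a_i\qquad\text{and}\qquad\tc^+(\gamma_{i,n},z_n)=\tm(p_{i,n},t_{i,n})+O(1).
\end{equation}

As $\Gamma$ is non-elementary, there are $\eta_i\in\Gamma$ with $\eta_ia_i\neq b_{i+1}$. Put
\[\gamma_n=\gamma_{k,n}\,\eta_{k-1}\,\gamma_{k-1,n}\cdots\eta_1\,\gamma_{1,n}.\]
Let $z\neq b_1$. Applying \eqref{eq.step} successively to the factors, and using the cocycle identity, we find that $\gamma_nz\to a_k$ and that $\tc^+(\gamma_n,z)$ is bounded. Since $z\neq b_1$ is arbitrary, the sequence $\gamma_n$ leaves every finite set. Similarly, (H3) gives $\gamma_n^{-1}w\to b_1$ for $w\neq a_k$.

Fix such $z$ and $w$. The points $q_n=(z,\gamma_n^{-1}w,0)$ and $q'_n=(\gamma_nz,w,0)$ converge in $\cflow$, and $\gamma_nq_n$ lies on the flow line of $q_n'$. So $\gamma_n\cdot\sigma(q_n)-\sigma(q'_n)$ belongs to $\sV^0_{q'_n}$. By \eqref{eq.beta}, its image under $\nu^*_{q_n'}$ is
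\[\beta^+(\gamma_nq_n)-\beta^+(q_n')=\tc^+(\gamma_n,z)+\beta^+(q_n)-\beta^+(q'_n),\]
which is bounded. Hence both $\sigma(q_n)$ and $\gamma_n\cdot\sigma(q_n)$ are bounded in $\sV$, and the action is not proper.
\end{proof}

The next lemma is the theorem of Stromquist--Woodall \cite{SW}, stated for increments of a continuous path instead of measures. We repeat their argument.

\begin{lemma}\label{lem.necklace}
Let $f:[0,T]\to\R^m$ be continuous and let $\theta\in[0,1]$. There are at most $m+1$ intervals $[a_i,b_i]\subset[0,T]$ with
\[\sum_i\big(f(b_i)-f(a_i)\big)=\theta\,\big(f(T)-f(0)\big).\]
\end{lemma}
\begin{proof}
Glue the ends of $[0,T]$ to form a circle. The increments of $f$ define a finitely additive function $df$ on finite unions of arcs, which is continuous in the endpoints. Let $W$ be the set of $\theta\in[0,1]$ such that $df(K)=\theta(f(T)-f(0))$ for some union $K$ of at most $m$ non-overlapping arcs. It suffices to show that $W=[0,1]$. The set $W$ is closed and contains $1$. Taking complements shows that it is invariant under $\theta\mapsto1-\theta$.

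Let $K$ realize $\theta$, and cut the circle at an endpoint of one of its arcs. For $(z_0,\dots,z_m)$ in the unit sphere $S^m$, divide the resulting interval into consecutive intervals $J_i$ of lengths $Tz_i^2$. The map $z\mapsto\sum_i\operatorname{sign}(z_i)\,df(K\cap J_i)$ is continuous and odd. By the Borsuk--Ulam theorem it has a zero. The corresponding $m$ cuts divide $K$ into at most $2m$ arcs. These form two families, each carrying half of $df(K)$, and one of the families has at most $m$ arcs. So $\theta/2\in W$. Thus $W$ contains all dyadic rationals in $[0,1]$, and $W=[0,1]$.
\end{proof}

\begin{theorem}\label{thm.criterion}
Let $\Gamma$ be non-elementary word hyperbolic, let $\rho:\Gamma\to\GL(\sV)$ have a neutral splitting, and let $u$ be a cocycle. The following are equivalent:
\begin{enumerate}
\item the action of $\Gamma$ on $\sV$ through $(\rho,u)$ is proper;
\item $\tM(\mu)\neq0$ for every flow invariant probability measure $\mu$ on $\flow$;
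\item there is a linear form $\psi$ on $\sV^0$ with $\inf_\gamma\psi(\tM(\gamma))/t_\gamma>0$, the infimum being over elements of infinite order;
\item $0\notin\MSpec(\rho,u)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1)$\Rightarrow$(2). Suppose $\tM(\mu)=0$, and let $m=\dim\sV^0$. For every $n\geq1$ we have $\int\tm(p,n)\,d\mu=0$. So $0$ lies in the convex hull of the compact set $\tm(\flow,n)$. By Carath\'eodory's theorem,
\[\sum_{i=0}^m\theta_i\,\tm(p_i,n)=0\]
for some $p_i\in\flow$ and some $\theta_i\geq0$ with sum $1$. For each $i$, apply Lemma \ref{lem.necklace} with $\theta=\theta_i$ to the path
\[[0,n]\ni t\longmapsto(\tm(p_i,t),\,t)\in\sV^0\times\R.\]
Its increment over $[a,b]$ is $(\tm(\phi_ap_i,b-a),\,b-a)$. Altogether we obtain at most $(m+1)(m+2)$ orbit segments of total duration $n$, on which the values of $\tm$ add up to $0$. The bound on the number of segments does not depend on $n$. By Proposition \ref{prop.glue} the action is not proper.

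(2)$\Rightarrow$(3). The set of all $\tM(\mu)$ is compact and convex, and it contains each $\tM(\gamma)/t_\gamma$. Separate it from $0$ by a linear form.

(3)$\Rightarrow$(4) is immediate.

(4)$\Rightarrow$(1). We follow \cite{Gh}. If the action is not proper, there are distinct $\gamma_n\in\Gamma$ and $v_n\in\sV$ such that $v_n$ and $\gamma_n\cdot v_n$ are bounded. After extraction, $\gamma_n\to a$ and $\gamma_n^{-1}\to b$. Multiplying on the left by a fixed element, we may assume that $a\neq b$. By (H3) and \eqref{eq.margulis}, $\tM(\gamma_n)$ is bounded. Also $t_{\gamma_n}\to\infty$, because the action on $\cflow$ is proper. So $0\in\MSpec(\rho,u)$.
\end{proof}

\subsection{Deformation of Fuchsian representations}

For irreducible $\tR$ the following theorem is due to Labourie \cite{Lab01}, and so is the idea of averaging over the Liouville measure. Taking $\tR=\tAd\circ\iota$ gives Theorem \ref{thm.A}(1).

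\begin{theorem}\label{thm.fuchsian}
Let $\mathsf L$ be $\SL_2(\R)$ or $\PSL_2(\R)$, and let $j:\Gamma\to\mathsf L$ be a discrete faithful representation of a closed surface group. Let $\tR:\mathsf L\to\GL(\sV)$ be any finite dimensional representation. Then no affine action of $\Gamma$ on $\sV$ with linear part $\tR\circ j$ is proper.
\end{theorem}
\begin{proof}
Here we write $H=\operatorname{diag}(1,-1)$. Identify $\cflow$ with $\PSL_2(\R)$, with the flow $g\mapsto g\exp(tH/2)$. By Remark \ref{rem.examples} there is a neutral splitting with $\nu^*_g=\pi_0\tR(g)^{-1}$, where $\pi_0$ is the projection to the zero weight space. Choose a smooth equivariant map $\sigma_1$ in Lemma \ref{lem.section}, and regard it as a function on $\mathsf L$.

View $X\in\fsl_2(\R)$ as a left invariant vector field. The function
\[\vartheta_X(g)=\tR(g)^{-1}(X\sigma_1)(g)\]
descends to the compact quotient $j(\Gamma)\backslash\mathsf L$. Differentiating, we obtain
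\[\vartheta_{[X,Y]}=X\vartheta_Y-Y\vartheta_X+d\tR(X)\vartheta_Y-d\tR(Y)\vartheta_X.\]
Let $\bar\vartheta_X$ be the integral of $\vartheta_X$ for the Haar probability measure. The first two terms on the right integrate to zero. So $X\mapsto\bar\vartheta_X$ is a cocycle of the Lie algebra $\fsl_2(\R)$ with values in $\sV$. By Whitehead's lemma there is $v\in\sV$ with $\bar\vartheta_X=d\tR(X)v$ for all $X$.

We have $\tm(g,1)=\frac12\int_0^1\pi_0\vartheta_H(g\exp(tH/2))\,dt$. So the Liouville measure $\mu$ satisfies
\[\tM(\mu)=\tfrac12\pi_0\bar\vartheta_H=\tfrac12\pi_0\,d\tR(H)v=0.\]
By Theorem \ref{thm.criterion} the action is not proper.
\end{proof}

\subsection{Deformation of non-Fuchsian representations}

Let $\rho:\Gamma\to\sG$ be Hitchin. For $\psi\in\fa^*$ we define
\[\cK_\psi(\rho)=\Big\{[u]\in H^1(\Gamma,\fg)\ \Big|\ \inf_{\gamma\neq e}\frac{\psi(\tM_u(\gamma))}{t_\gamma}>0\Big\}.\]
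This set does not depend on the hyperbolic metric used to define $t_\gamma$. It is a convex cone. It is open, because the linear maps $[u]\mapsto\tM_u(\gamma)/t_\gamma$ are pointwise bounded on a finite dimensional space, and hence uniformly bounded.

\begin{theorem}\label{thm.main}
Let $\rho:\Gamma\to\sG$ be a Hitchin representation of a closed surface group. Then $(\rho,u)(\Gamma)$ acts properly on $\fg$ if and only if $[u]\in\bigcup_{\psi}\cK_\psi(\rho)$. If $\rho$ is Fuchsian, this set is empty. If $\rho$ is not Fuchsian, then $\cK_\varphi(\rho)$ is not empty.
\end{theorem}
\begin{proof}
The first two assertions follow from Theorems \ref{thm.criterion} and \ref{thm.fuchsian}. Let $\rho$ be non-Fuchsian, and suppose first that $\fg$ is simply laced. Take $j$ and $\varepsilon$ from Theorem \ref{thm.domination}. Conjugating $\rho$ does not affect the statement. So Theorem \ref{thm.convex} provides a smooth path $\rho_t$ from $\iota\circ j$ to $\rho$ along which each $L_{\rho_t}(\gamma)$ is convex. Let $u$ be its tangent cocycle at $t=1$. By \eqref{eq.derivative} and convexity, for all $\gamma\neq e$,
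\[\frac2d\,\varphi(\tM_u(\gamma))=\frac{d}{dt}\Big|_{t=1}L_{\rho_t}(\gamma)\geq L_\rho(\gamma)-\ell_j(\gamma)\geq\varepsilon L_\rho(\gamma)\geq\varepsilon\,\ell_j(\gamma).\]
Hence $[u]\in\cK_\varphi(\rho)$.

In general, apply this to the group $\sG'$ of Lemma \ref{lem.fold}. We get a cocycle $u'$ with values in $\fg'$ which satisfies the inequality above. The $\tB$-orthogonal projection $\fg'\to\fg$ is $\sG$-equivariant, so the image $u$ of $u'$ is a cocycle. In \eqref{eq.phiM} we may take $h\in\sG$, and then $\tAd_hH\in\fg$. Therefore $\varphi(\tM_u(\gamma))=\varphi(\tM_{u'}(\gamma))$ for all $\gamma\neq e$, and $[u]\in\cK_\varphi(\rho)$.
\end{proof}

\begin{corollary}
For a non-Fuchsian Hitchin representation $\rho:\Gamma\to\SL_3(\R)$, the classes of proper cocycles form exactly two non-empty opposite open convex cones, $\pm\cK_\varphi(\rho)$. They are the deformations which uniformly increase, or uniformly decrease, all Hilbert lengths.
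\end{corollary}
\begin{proof}
Replacing $\gamma$ by $\gamma^{-1}$ replaces $h$ by $hs$ in the formula for $\tM$, and gives $\tM(\gamma^{-1})=-\omega_0\tM(\gamma)$. Hence $\cK_\psi(\rho)\subset\cK_{\psi-\psi\circ\omega_0}(\rho)$. For $\fsl_3(\R)$ the form $\psi-\psi\circ\omega_0$ is a multiple of $\varphi$. Now apply Theorem \ref{thm.main}.
\end{proof}

\begin{thebibliography}{BBFS13}

\bibitem[BBFS13]{BBFS} M.~Bestvina, K.~Bromberg, K.~Fujiwara, and J.~Souto. Shearing coordinates and convexity of length functions on Teichm\"uller space. \emph{Amer. J. Math.}, 135, 2013.

\bibitem[BCS26]{BCS} M.~Bridgeman, R.~Canary, and A.~Sambarino. Bending, entropy and proper affine actions of surface groups. arXiv:2602.20146.

\bibitem[BD14]{BD} F.~Bonahon and G.~Dreyer. Parameterizing Hitchin components. \emph{Duke Math. J.}, 163, 2014.

\bibitem[Ben00]{Ben} Y.~Benoist. Propri\'et\'es asymptotiques des groupes lin\'eaires. II. \emph{Adv. Stud. Pure Math.}, 26:33--48, 2000.

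\bibitem[Bon96]{Bon} F.~Bonahon. Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form. \emph{Ann. Fac. Sci. Toulouse Math. (6)}, 5, 1996.

\bibitem[DGK20]{DGK} J.~Danciger, F.~Gu\'eritaud, and F.~Kassel. Proper affine actions for right-angled Coxeter groups. \emph{Duke Math. J.}, 169:2231--2280, 2020.

\bibitem[DZ19]{DZ} J.~Danciger and T.~Zhang. Affine actions with Hitchin linear part. \emph{Geom. Funct. Anal.}, 29:1369--1439, 2019.

\bibitem[FG06]{FG} V.~Fock and A.~Goncharov. Moduli spaces of local systems and higher Teichm\"uller theory. \emph{Publ. Math. IH\'ES}, 103:1--211, 2006.

\bibitem[Gho23]{Gh} S.~Ghosh. Deformation of Fuchsian representations and proper affine actions. arXiv:2312.16655.

\bibitem[Gho24]{Gh2} S.~Ghosh. Affine Anosov representations. arXiv:2412.17422.

\bibitem[GLM09]{GLM} W.~Goldman, F.~Labourie, and G.~Margulis. Proper affine actions and geodesic flows of hyperbolic surfaces. \emph{Ann. of Math. (2)}, 170:1051--1083, 2009.

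\bibitem[GM00]{GM} W.~Goldman and G.~Margulis. Flat Lorentz 3-manifolds and cocompact Fuchsian groups. \emph{Contemp. Math.}, 262:135--145, 2000.

\bibitem[Gro87]{Gro} M.~Gromov. Hyperbolic groups. In \emph{Essays in group theory}, pages 75--263. Springer, 1987.

\bibitem[GT17]{GT} S.~Ghosh and N.~Treib. Affine Anosov representations and proper actions. arXiv:1711.09712.

\bibitem[Gup26]{Gup} S.~Gupta. Length-convexity and domination for Hitchin representations. arXiv:2610.24606.

\bibitem[GW12]{GW} O.~Guichard and A.~Wienhard. Anosov representations: domains of discontinuity and applications. \emph{Invent. Math.}, 190:357--438, 2012.

\bibitem[IO20]{IO} T.~Ishibashi and H.~Oya. Wilson lines and their Laurent positivity. arXiv:2011.14260.

\bibitem[Kin61]{Kin} J.~F.~C. Kingman. A convexity property of positive matrices. \emph{Quart. J. Math. Oxford (2)}, 12:283--284, 1961.

\bibitem[KS]{KS} F.~Kassel and I.~Smilga. Affine properness criterion for Anosov representations and generalizations. In preparation, as cited in \cite{Gh}.

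\bibitem[Lab01]{Lab01} F.~Labourie. Fuchsian affine actions of surface groups. \emph{J. Differential Geom.}, 59:15--31, 2001.

\bibitem[Lab06]{Lab06} F.~Labourie. Anosov flows, surface groups and curves in projective space. \emph{Invent. Math.}, 165:51--114, 2006.

\bibitem[Lab22]{Lab22} F.~Labourie. Entropy and affine actions for surface groups. \emph{J. Topol.}, 15:1017--1033, 2022.

\bibitem[Lus93]{Lus93} G.~Lusztig. \emph{Introduction to quantum groups}. Progr. Math. 110. Birkh\"auser, 1993.

\bibitem[Lus94]{Lus94} G.~Lusztig. Total positivity in reductive groups. In \emph{Lie theory and geometry}, Progr. Math. 123, pages 531--568. Birkh\"auser, 1994.

\bibitem[LZ17]{LZ} G.-S. Lee and T.~Zhang. Collar lemma for Hitchin representations. \emph{Geom. Topol.}, 21:2243--2280, 2017.

\bibitem[Mar83]{Mar} G.~Margulis. Free completely discontinuous groups of affine transformations. \emph{Dokl. Akad. Nauk SSSR}, 272:785--788, 1983.

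\bibitem[Mes07]{Mess} G.~Mess. Lorentz spacetimes of constant curvature. \emph{Geom. Dedicata}, 126:3--45, 2007.

\bibitem[Min05]{Min} I.~Mineyev. Flows and joins of metric spaces. \emph{Geom. Topol.}, 9:403--482, 2005.

\bibitem[Sam24]{Sam} A.~Sambarino. Asymptotic properties of infinitesimal characters and applications. arXiv:2406.06250.

\bibitem[Sco78]{Sco} P.~Scott. Subgroups of surface groups are almost geometric. \emph{J. London Math. Soc. (2)}, 17:555--565, 1978. Correction, 32:217--220, 1985.

\bibitem[Smi16]{Smi} I.~Smilga. Proper affine actions on semisimple Lie algebras. \emph{Ann. Inst. Fourier}, 66:785--831, 2016.

\bibitem[SW85]{SW} W.~Stromquist and D.~R. Woodall. Sets on which several measures agree. \emph{J. Math. Anal. Appl.}, 108:241--248, 1985.

\bibitem[Tho17]{Tho} N.~Tholozan. Volume entropy of Hilbert metrics and length spectrum of Hitchin representations into $\mathrm{PSL}(3,\R)$. \emph{Duke Math. J.}, 166, 2017.

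\bibitem[Wol87]{Wolp} S.~Wolpert. Geodesic length functions and the Nielsen problem. \emph{J. Differential Geom.}, 25:275--296, 1987.

\bibitem[Wol12]{Wolf} M.~Wolf. The Weil--Petersson Hessian of length on Teichm\"uller space. \emph{J. Differential Geom.}, 91, 2012. arXiv:0902.0203.

\end{thebibliography}

\end{document}
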